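\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,mathtools}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proposition*}{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
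\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\UU}{\mathrm{U}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\adeg}{\widehat{\deg}}

\title{Cycle Complexity of CM Classes and of Ball Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cycle complexity conjecture of Bergeron, \c{S}eng\"un and Venkatesh for the CM part of the homology of every congruence arithmetic hyperbolic $3$-manifold. We also prove its analogue for the entire codimension one homology of compact congruence ball quotients of the simplest type. The known unconditional case rests on totally geodesic surfaces, which are not available here. Instead we obtain the relevant classes from the equivariant coherent cohomology of non-degenerate line bundles on CM abelian schemes, where Arakelov theory measures their integral structure.
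\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Bergeron, \c{S}eng\"un and Venkatesh proposed in \cite{BSV} that the homology of an arithmetic manifold is spanned by cycles of low complexity. Their precise conjecture concerns congruence covers $M$ of a fixed arithmetic hyperbolic $3$-manifold $M_0$. It predicts that $H_2(M,\RR)$ is spanned by surfaces whose genus is bounded by a power of $\vol(M)$. Such a bound controls the regulator in the Cheeger--M\"uller formula, which is one of the obstacles to proving that the torsion of $H_1(M,\ZZ)$ grows exponentially.

We establish the conjecture for all classes with complex multiplication. The manifold $M$ is attached to a quaternion algebra over a number field $F$ with one complex place. The \emph{CM part} of its homology is the contribution of the automorphic representations that are induced from Hecke characters of quadratic extensions of $F$, see Definition \ref{def_cm}. These extensions are allowed to vary with $M$.

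\begin{theorem*}[Theorem \ref{main_Q}]
Let $M_0$ be a congruence arithmetic hyperbolic $3$-orbifold, compact or not. There is a constant $C$ with the following property. For every congruence manifold $M$ covering $M_0$, the CM part of $H_2(M,\CC)$ is spanned by classes of closed oriented embedded surfaces of total genus at most $C\vol(M)^C$.
\end{theorem*}

We prove nothing about the remaining classes of a $3$-manifold. For quotients of the complex ball, on the other hand, the method reaches every class of codimension one.

\begin{theorem*}[Theorem \ref{main_U}]
Let $M_0$ be a compact congruence ball quotient of the simplest type and of complex dimension $n\geq 2$. There is a constant $C$ with the following property. For every congruence manifold $M$ covering $M_0$, the space $H_{2n-1}(M,\QQ)$ is spanned by closed oriented embedded hypersurfaces of volume at most $C\vol(M)^C$, and $H^1(M,\QQ)$ is spanned by integral classes of harmonic norm at most $C\vol(M)^C$.
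\end{theorem*}

Linear algebra on a triangulation gives bounds that are exponential in the volume. Brock and Dunfield \cite{BD} showed that exponential growth does occur among general hyperbolic $3$-manifolds. Two cases of the conjecture are treated in \cite{BSV}. The first is the base change part of the homology of principal congruence covers, when $F$ is imaginary quadratic and the quaternion algebra is a division algebra that descends to $\QQ$. It is spanned by totally geodesic surfaces. The second concerns Bianchi manifolds whose cuspidal cohomology comes from a single non-CM elliptic curve, and it assumes the Frey--Szpiro conjecture and an equivariant Birch--Swinnerton-Dyer conjecture.

CM classes were used by Labesse--Schwermer \cite{LaS} and Clozel \cite{Cl} to produce covers with positive first Betti number. They also exist when $[F:\QQ]$ is odd, in which case $M$ contains no totally geodesic surface. A ball quotient of dimension $n\geq2$ never contains a totally geodesic real hypersurface. Its first cohomology was constructed from theta series by Kazhdan \cite{Ka} and Shimura \cite{Sh79}, and these series exhaust it by the work of Gelbart--Rogawski \cite{GR} and Bergeron--Millson--M{\oe}glin \cite{BMM}. Their periods are related to CM abelian varieties in \cite{Sh79} and by Murty--Ramakrishnan \cite{MR}. Those results hold up to algebraic factors or up to isogeny, whereas our problem is about the size of integral classes.

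\subsection*{Outline of the argument}

\subsubsection*{Short summary}
A homomorphism $\pi_1(M)\to\ZZ$ with small values on short loops is dual to a small hypersurface. Theta series give homomorphisms to $\CC$ that are easy to estimate, and the difficulty is to make them integral. For this we let the arithmetic group act on a CM abelian scheme, preserving a line bundle that is non-degenerate but not ample. An invariant cohomology class of this bundle restricts along the zero section to a class in group cohomology, and the latter is integral by construction. Kings and Sprang \cite{KS} use restriction of equivariant coherent classes in this way, for the Poincar\'e bundle, to prove the integrality of Hecke $L$-values.

\subsubsection*{Integral theta classes}
Let $\cA$ be an abelian scheme of dimension $g$ over the integers of a number field $k$, with generic fibre $A$. Let $\cL$ be a symmetric non-degenerate line bundle of index $q$, as in Section \ref{sec_def}, and let $\Delta$ be a group acting on the pair. The module $P=H^q(\cA,\cL)$ is projective of some rank $r$, and restriction to the zero section gives a map
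\[
P^\Delta\longrightarrow H^q(\Delta,\cO_k).
\]
For ball quotients we have $q=1$. For $3$-manifolds we have $q=2$, and $\Delta$ is the product of the Kleinian group with a cyclic group of units, which we use to descend to degree one. The arithmetic Riemann--Roch theorem provides small elements of $P$.

\begin{proposition*}[Proposition \ref{small}]
The module $P$ contains a $\QQ$-basis of $P\otimes\QQ$ whose elements have norm at most $C_g\, r\,[k:\QQ]\rd(k)\exp(\hgt(A)/2)$ at every complex embedding. Here $\rd$ is the root discriminant and $\hgt$ is the Faltings height.
\end{proposition*}

\subsubsection*{Generation in polynomial level}
Over $\CC$ these classes are theta lifts from $\UU(1)$, so they span the cohomology we are interested in. We need a quantitative form of this fact. A local analysis of the Weil representation shows that in level $N$ it suffices to use line bundles with $r\leq N^C$ (Proposition \ref{level}).

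\subsubsection*{Conjugates and traces}
To pass from $\cO_k$ to $\ZZ$ we take traces, so every Galois conjugate of a class has to be bounded. As in Kufner's treatment of Eisenstein--Kronecker classes \cite{Ku}, compatibility with base change identifies each conjugate with the corresponding class on the conjugate abelian variety. It is therefore another theta series. The outcome is a bound that is polynomial in $N$ and in $\exp(\hgt(A))$. This agrees with the expectation in \cite{BSV} that the complexity of cycles reflects a height.

For ball quotients the CM field is fixed. For $3$-manifolds it varies, and we need the height to be logarithmic in its discriminant. This follows from the averaged Colmez formula \cite{AGHM,YZ} and the recent theorem that Landau--Siegel zeros do not exist \cite{OA}, see also \cite{Ba,Ke}. That theorem is used only in Proposition \ref{height}.

\subsection*{Outline of the paper}
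Section \ref{sec_manifolds} introduces the manifolds and reduces the problem to a bound for homomorphisms. Section \ref{sec_theta} defines the theta classes and describes them through the Heisenberg group. Section \ref{sec_arakelov} contains the Arakelov estimate. In Section \ref{sec_data} we specialize to unitary groups and carry out the archimedean computations. Section \ref{sec_lifts} shows that theta classes of polynomial level span, and Section \ref{sec_main} completes the proofs.

\subsection*{Notations}
For a number field $k$ we write $\cO_k$ for its ring of integers, $d_k$ for the absolute value of its discriminant, and $\rd(k)=d_k^{1/[k:\QQ]}$. The stable Faltings height of an abelian variety $A$ is $\hgt(A)$. Its normalization will not matter. The adeles and finite adeles of the base field $F$ are $\AA$ and $\AA_f$. The letter $C$ stands for a positive constant that may change from one occurrence to the next. It depends only on $M_0$ and on the choices fixed in Section \ref{sec_manifolds}. A constant $C_g$ depends only on $g$.

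\section{Arithmetic manifolds and cycles}\label{sec_manifolds}
We fix the two families of manifolds, define CM classes, and explain how a bound for a homomorphism yields a bound for a cycle.

\subsection{The two settings}
We treat the following cases in parallel.
\begin{itemize}
\item[(Q)] The number field $F$ has exactly one complex place $v_0$. The quaternion algebra $B/F$ is ramified at all real places, $\cO_B$ is a maximal order, and $G$ is the group of elements of reduced norm one. We put $\Gamma(N)=G(F)\cap(1+N\cO_B)$.
\item[(U)] The field $F\neq\QQ$ is totally real and $L/F$ is a CM extension. The Hermitian $L$-space $W$ has dimension $m=n+1\geq3$, has signature $(n,1)$ at one real place $v_0$, and is definite at the others. We fix an $\cO_L$-order $\cO\subset\End_L(W)$ that is stable under the adjoint involution, and put $G=\SU(W)$ and $\Gamma(N)=G(F)\cap(1+N\cO)$.
\end{itemize}
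The group $G_\infty=G(F\otimes\RR)$ is the product of a compact group with $\SL_2(\CC)$ or $\SU(n,1)$. It is connected and semisimple. Let $K_\infty$ be a maximal compact subgroup, let $X=G_\infty/K_\infty$, and let $\frp$ be the tangent space at the base point. The congruence defining $\Gamma(N)$ also defines a compact open subgroup $U(N)=\prod_vU_v(N)$ of $G(\AA_f)$. By strong approximation $\Gamma(N)$ is dense in $U(N)$, and $G(F)\backslash G(\AA)/U(N)=\Gamma(N)\backslash G_\infty$.

For $N\geq3$ the group $\Gamma(N)$ acts freely on $X$. A \emph{congruence quotient} is a quotient of $X$ by a lattice in the identity component of the isometry group that contains some $\Gamma(N)$. Case (Q) gives the congruence arithmetic hyperbolic $3$-orbifolds, and case (U) gives the compact congruence ball quotients of the simplest type.

Fix a congruence quotient $M_0=\Gamma_0\backslash X$ and an integer $N_0\geq3$ with $\Gamma(N_0)\subset\Gamma_0$. All levels $N$ below are multiples of $N_0$. By a theorem of Lubotzky \cite[Section 6.1]{LS}, the level of a congruence subgroup is polynomially bounded by its index. Thus a congruence cover $M=\Gamma\backslash X$ of $M_0$ satisfies
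\begin{equation}\label{level_index}
\Gamma\supset\Gamma(N)\quad\text{for some }N\leq C\vol(M)^C.
\end{equation}

\subsection{CM classes}
We regard a $1$-form on $\Gamma(N)\backslash X$ as a $K_\infty$-equivariant linear map $\frp\to C^\infty(\Gamma(N)\backslash G_\infty)$, and call its values its coefficients. By Kuga's lemma the form is harmonic if and only if the Casimir operator kills its coefficients.

Consider case (Q) and a quadratic extension $L/F$. Let $\Pi_L$ be the span of the restrictions to $G(\AA)$ of the automorphic forms in those representations of $(B\otimes_F\AA)^\times$ whose Jacquet--Langlands transfer is cuspidal and induced from a Hecke character of $L$. If $\Pi_L\neq0$, then $L_v$ is a field at every place where $B$ ramifies. Hence $L$ is totally imaginary and splits $B$.

\begin{definition}\label{def_cm}
Let $H^1_L(N)\subset H^1(\Gamma(N),\CC)$ be the space of classes of harmonic forms with coefficients in $\Pi_L$. A class in $H^1(M,\CC)$ is a \emph{CM class} if its pullback lies in $\sum_LH^1_L(N)$ for some $N$. The \emph{CM part} of $H_2(M,\CC)$ consists of the classes whose Poincar\'e dual in $H^1(M,\CC)$ is a CM class.
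\end{definition}

CM classes are cuspidal, so they vanish on the cusp groups. The lattice $\Gamma_0$ lies in the commensurator $B^\times/F^\times$, and conjugation by $B^\times$ preserves $\Pi_L$. The transfer of a CM class to $M$ is therefore a CM class. To unify the notation we put $H^1_L(N)=H^1(\Gamma(N),\CC)$ in case (U).

\subsection{From homomorphisms to cycles}
Fix a word length $|\cdot|$ on $\Gamma(N_0)$. For a homomorphism $c\colon\Gamma(N)\to\CC$ put
\[
\lVert c\rVert=\sup_{\gamma\neq1}|c(\gamma)|/|\gamma|.
\]

\begin{lemma}\label{cycles}
Let $M=\Gamma\backslash X$ be a manifold with $\Gamma(N)\subset\Gamma\subset\Gamma_0$, and let $c\colon\Gamma(N)\to\ZZ$ be a homomorphism that vanishes on all cusp groups. The transfer of $c$ to $M$ is dual to a closed oriented embedded hypersurface of volume at most $N^C\lVert c\rVert$. In case \textup{(Q)} the total genus satisfies the same bound. If $M$ is compact, so does the harmonic norm of the transfer.
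\end{lemma}

\begin{proof}
Remove from $X$ a $\Gamma_0$-invariant family of disjoint horoballs at the cusps, if there are any. Fix a $\Gamma_0$-invariant smooth triangulation of the remainder. Choose representatives for the $\Gamma(N)$-orbits of vertices of the form $\gamma_ix_i$, where $x_i$ lies in a fixed finite set, $\gamma_i\in\Gamma(N_0)$, and $|\gamma_i|\leq[\Gamma(N_0):\Gamma(N)]\leq N^C$. Define $f(\gamma\gamma_ix_i)=c(\gamma)$ for $\gamma\in\Gamma(N)$. If $\gamma_ix_i$ and $\gamma\gamma_jx_j$ are adjacent, then $\gamma_i^{-1}\gamma\gamma_j$ lies in a fixed finite set, so $|\gamma|\leq N^C$. The coboundary of $f$ is thus an invariant integral cocycle that represents $c$ and is bounded by $N^C\lVert c\rVert$.

Summing over the sheets gives a cocycle on the truncation of $M$, with a bound of the same form. This truncation has at most $N^C$ simplices. On its boundary the cocycle is the coboundary of an integral function, again with such a bound. We extend that function by zero and subtract its coboundary.

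The resulting cocycle defines a map to $\RR/\ZZ$ that is affine on simplices and zero on the vertices and on the boundary. The preimage of $1/2$ is a closed dual hypersurface. It consists of at most $N^C\lVert c\rVert$ hyperplane sections of simplices, which bounds its volume, its Euler characteristic and its number of components. The $L^2$-norm of the differential of the map bounds the harmonic norm.
\end{proof}

\section{Theta classes}\label{sec_theta}
We attach classes in group cohomology to non-degenerate line bundles and express them by theta series.

\subsection{The construction}\label{sec_def}
Let $R$ be a field of characteristic zero or the ring of integers of a number field. Let $\cA/R$ be an abelian scheme of relative dimension $g$, and let $\mu\colon\cA\to\cA^\vee$ be a symmetric isogeny. Let $\cL$ be the pullback of the Poincar\'e bundle along $(\mathrm{id},\mu)$. It is symmetric, non-degenerate and trivialized along the zero section.

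On each fibre $\cL$ has cohomology in exactly one degree $q$, the \emph{index} \cite[\S16]{Mu}. By semicontinuity the index is constant. Hence $P=H^q(\cA,\cL)$ is projective of rank $r=|\chi(\cL)|$, its formation commutes with base change, and the other cohomology groups vanish.

Let a group $\Delta$ act on $\cA$ by automorphisms $\gamma$ with $\gamma^\vee\mu\gamma=\mu$. The action lifts uniquely to an action on $\cL$ that preserves the trivialization. The spectral sequence of equivariant cohomology gives $H^q(\cA,\Delta;\cL)=P^\Delta$.

\begin{definition}
The \emph{theta class} of $\xi\in P^\Delta$ is its image $c(\xi)$ under the restriction to the zero section
\[
P^\Delta=H^q(\cA,\Delta;\cL)\longrightarrow H^q(\Delta,R).
\]
\end{definition}

Both steps of the construction are functorial. Thus $c$ is $R$-linear and commutes with base change and with analytification.

\subsection{The Heisenberg description}\label{sec_heis}
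We recall the description of line bundles on complex tori by Heisenberg representations, cf.\ \cite[Chapters 2 and 7]{Po}. Let $(W,\langle\cdot,\cdot\rangle)$ be a symplectic $\QQ$-space of dimension $2g$, and let $J$ be a complex structure on $W_\RR$ that preserves the form. Assume that the Hermitian form
\[
H(x,y)=\langle Jx,y\rangle+i\langle x,y\rangle
\]
has signature $(g-q,q)$ with $q<g$. A \emph{majorant} is a positive Hermitian form obtained by changing the sign of $H$ on a maximal negative subspace. The group $\UU(H)$ permutes the majorants transitively.

A lattice $\Lambda\subset W$ is \emph{even} if $\langle\Lambda,\Lambda\rangle\subset2\ZZ$. We write $\Lambda^\sharp$ for its dual lattice. Let $A_\Lambda=W_\RR/\Lambda$, and let $\cL_\Lambda$ be the line bundle with Appell--Humbert data $(H,1)$. It has index $q$. Over $\CC$, the pairs of Section \ref{sec_def} with $q<g$ are exactly the pairs $(A_\Lambda,\cL_\Lambda)$ with $A_\Lambda$ algebraic. We have $r=[\Lambda^\sharp:\Lambda]^{1/2}$, and this is also the covolume of $\Lambda$ for every majorant. In the unitary trivialization, smooth sections of $\cL_\Lambda$ are functions on $W_\RR$ with $f(x+\lambda)=\exp(\pi i\langle x,\lambda\rangle)f(x)$.

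Let $\sS$ and $S$ be the Schwartz spaces of the real and of the finite adelic Schr\"odinger representation. The Heisenberg operators $\rho$ on $\sS$ and $\sigma$ on $S$ satisfy
\[
\rho(x)\rho(y)=\exp(\pi i\langle x,y\rangle)\rho(x+y),\qquad
\sigma(x)\sigma(y)=\psi(\langle x,y\rangle/2)\sigma(x+y),
\]
where $\psi$ is the character of the finite adeles of $\QQ$ that extends $\exp(-2\pi i\,\cdot)$ on $\QQ$. Let $\Theta\colon\sS\otimes S\to\CC$ be the theta distribution, and let $S_\Lambda\subset S$ be the subspace fixed by $\sigma(\Lambda)$. This subspace has dimension $r$ and is irreducible under $\sigma(\Lambda^\sharp)$. The map
\begin{equation}\label{brezin}
\sS\otimes S_\Lambda\longrightarrow C^\infty(A_\Lambda,\cL_\Lambda),\qquad
\varphi\otimes\xi\longmapsto\bigl(x\mapsto\Theta(\rho(x)\varphi\otimes\xi)\bigr)
\end{equation}
is an isomorphism. It is isometric for the Haar probability measure on $A_\Lambda$, and it turns $d\rho$ into the Chern connection. The group $\Sp(W)$ acts on $\sS\otimes S$, compatibly with the Heisenberg operators and fixing $\Theta$. Under (\ref{brezin}) this action is $f\mapsto f\circ\gamma^{-1}$.

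The Dolbeault complex of $\cL_\Lambda$ is therefore $\cK^\bullet\otimes S_\Lambda$, where $(\cK^\bullet,\dbar)$ is the Koszul complex of the operators $d\rho(W^{0,1})$ on $\cK^0=\sS$. An orthogonal decomposition of $W_\RR$ into complex lines writes $\cK^\bullet$ as a completed tensor product of two-term complexes. The differential is the annihilation operator for a positive line and the creation operator for a negative line. Hence the cohomology of $\cK^\bullet$ is a line in degree $q$, whose harmonic generator $\varphi^0$ is a product of Gaussians. We give $\varphi^0$ norm one.

The metaplectic double cover of $\UU(H)$ acts on this line by a character. Restriction to the rotations of a positive line shows that the character is $\det^{1/2}$. Let $\omega=\omega_J$ be the metaplectic representation on $\sS$ twisted by $\det^{-1/2}$. It is a unitary representation of $\UU(H)$ itself, and it acts trivially on $H^q(\cK^\bullet)$. For $\gamma\in\Sp(W)\cap\UU(H)$ we write the action on $\sS\otimes S$ as $\varphi\otimes\xi\mapsto\omega(\gamma)\varphi\otimes\gamma\xi$. This defines a unitary action on $S$, and $\xi\mapsto\varphi^0\otimes\xi$ gives an equivariant identification
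\begin{equation}\label{S_is_P}
S_\Lambda=H^q(A_\Lambda,\cL_\Lambda).
\end{equation}
It is an isometry for the harmonic norm of any majorant, taken with the probability measure.

\begin{lemma}\label{scalar}
Suppose that $e\Lambda^\sharp\subset\Lambda$ for an integer $e\geq1$, and that $\gamma\in\Sp(W)\cap\UU(H)$ satisfies $(\gamma-1)\Lambda\subset8e\Lambda$. Then $\gamma$ acts on $S_\Lambda$ by a scalar $z$ with $z^8=\det(\gamma)^4$.
\end{lemma}

\begin{proof}
Put $\Lambda'=2\Lambda$. For $x\in\Lambda'^\sharp$ we have $\gamma x-x\in2\Lambda'$, so $\sigma(\gamma x)=\sigma(x)$ on $S_{\Lambda'}$. By Schur's lemma $\gamma$ acts on $S_{\Lambda'}\supset S_\Lambda$ by a scalar $z$.

Choose a self-dual lattice $\Lambda_1$ between $\Lambda$ and $\Lambda^\sharp$, and a symplectic basis of it. In the corresponding model the characteristic function $\xi_0$ of $\widehat{\ZZ}^g$ lies in $S_{\Lambda'}$. We have $\gamma\equiv1$ modulo $8$ on $\Lambda_1$. By the classical theta transformation formula, a metaplectic lift of $\gamma$ multiplies the distribution $\Theta(\,\cdot\otimes\xi_0)$ by an eighth root of unity. Since $\Theta(\omega(\gamma)\varphi\otimes z\xi_0)=\Theta(\varphi\otimes\xi_0)$, the claim follows.
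\end{proof}

\begin{lemma}\label{forms}
Let a subgroup of $\UU(H)$ act on a contractible manifold $D$, and let $\Delta$ act on $(A_\Lambda,\cL_\Lambda)$ through this subgroup. Let $\varphi=\sum_i\varphi^{i,q-i}$ be invariant under the subgroup, where $\varphi^{i,q-i}$ is an $i$-form on $D$ with values in $\cK^{q-i}$. Assume that $(d+\dbar)\varphi=0$ and that the values of $\varphi^{0,q}$ are cohomologous to $\varphi^0$. Then for $\xi\in S_\Lambda^\Delta$ the invariant closed form $\Theta(\varphi^{q,0}\otimes\xi)$ on $D$ represents $c(\xi)$.
\end{lemma}

\begin{proof}
To an open set $V\subset A_\Lambda$ assign the smooth $\cL_\Lambda$-valued forms on $D\times V$ that are of type $(0,\ast)$ along $V$. By the Poincar\'e and Dolbeault lemmas this is an equivariant resolution of $\cL_\Lambda$. The element $\varphi\otimes\xi$ is an invariant closed global section, so it defines a class in $H^q(A_\Lambda,\Delta;\cL_\Lambda)$. Restricting to a point of $D$ shows that this class maps to $\xi$. Restricting to $D\times\{0\}$ gives the stated form.
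\end{proof}

\section{Small integral classes}\label{sec_arakelov}
Here $R=\cO_k$ for a number field $k$, and $A$ is the generic fibre of $\cA$. For each embedding $\iota\colon k\to\CC$, the identification (\ref{S_is_P}) gives a norm $\lVert\cdot\rVert_\iota$ on $P\otimes_\iota\CC$. This makes $P$ a Hermitian vector bundle. For ample $\cL$ its slope and semistability are known from the work of Moret-Bailly \cite{MB} and Bost \cite{Bo}, and we follow Bost's argument.

\begin{proposition}\label{small}
The module $P$ contains a $\QQ$-basis of $P\otimes\QQ$ whose elements $\xi$ satisfy
\[
\lVert\xi\rVert_\iota\leq C_g\,r\,[k:\QQ]\rd(k)\exp(\hgt(A)/2)\qquad\text{for all }\iota.
\]
\end{proposition}

\begin{proof}
\emph{The slope.} Give each $A^\iota$ the flat K\"ahler metric of a majorant. Give $\cL$ the metric with invariant curvature for which the trivialization is an isometry. Then $[2]^\ast\cL\cong\cL^{\otimes4}$ isometrically. Since $[2]$ has degree $4^g$, the arithmetic intersection number $\widehat{c}_1(\cL)^{g+1}$ vanishes.

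The metrized tangent bundle is the pullback of $\Lie\cA$. Its arithmetic Todd class is therefore the pullback of $1+\frac12\widehat{c}_1(\Lie\cA)$, and its $R$-genus vanishes. The arithmetic Riemann--Roch theorem \cite{GS} now says that $\det R\Gamma(\cA,\cL)$, with its Quillen metric, has degree $\frac12\chi(\cL)\,\adeg(\Lie\cA)$. Here $\chi(\cL)=(-1)^qr$.

Each $A^\iota$ has volume $r$, so
\[
\adeg(\Lie\cA)/[k:\QQ]=-\hgt(A)-\tfrac12\log r+O_g(1).
\]
The Dolbeault complex of $A^\iota$ is an orthogonal sum of $r$ copies of $\cK^\bullet$. Its analytic torsion is thus $r$ times a number that depends only on $g$ and $q$. Finally, replacing the Riemannian measure by the probability measure divides all norms by $\sqrt r$. Together these facts give
\begin{equation}\label{slope}
\widehat{\mu}\coloneqq\frac{\adeg(P)}{r\,[k:\QQ]}=-\frac12\hgt(A)+\frac14\log r+O_g(1).
\end{equation}

\emph{Semistability.} The operators $\sigma(\Lambda^\sharp)$ generate a finite group of automorphisms of $\cL_\Lambda$ that cover translations by torsion points. These automorphisms are defined over a finite extension $k'$ of $k$. Each of them changes the integral model of $\cL$ by a fractional ideal and each metric by a constant. As it has finite order, it preserves the model and the metrics. So the group acts on $P\otimes\cO_{k'}$ by isometries, and it acts irreducibly on the generic fibre. The maximal destabilizing subbundle is invariant and hence is the whole bundle. Thus $P\otimes\cO_{k'}$ is semistable, and so are $P$ and $P^\vee$.

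\emph{Successive minima.} Regard $P$ as a Euclidean lattice of rank $r[k:\QQ]$, with squared norm $\sum_\iota\lVert\cdot\rVert_\iota^2$. Its dual lattice is $P^\vee\otimes\frd_k^{-1}$, where $\frd_k$ is the different. This bundle is semistable of slope $-\widehat{\mu}+\log\rd(k)$. Applying semistability to the line spanned by a non-zero vector shows that the vector has norm at least $\exp(\widehat{\mu})/\rd(k)$. By Banaszczyk's transference theorem \cite{Bz}, the product of the last minimum of a lattice and the first minimum of its dual is at most the rank. The claim now follows from (\ref{slope}).
\end{proof}

\section{Unitary data}\label{sec_data}
We return to the groups of Section \ref{sec_manifolds}. We describe the tori on which they act and compute the resulting differential forms.

\subsection{Definitions}\label{sec_data_def}
In case (Q), let $L/F$ be any totally imaginary quadratic extension that splits $B$. Write $B\otimes_FL=\End_L(W)$ with $m=\dim_LW=2$, and put $\cO=\cO_B\otimes_{\cO_F}\cO_L$. In both cases let $\tau$ be the non-trivial automorphism of $L/F$. Let $\ast$ be the product of quaternionic conjugation and $\tau$ in case (Q), and the adjoint involution in case (U). Then $\cO$ is stable under $\ast$, and $G$ is the special unitary group of $\ast$.

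Fix an integer $d\geq1$ such that the dual of $\cO$ for the trace form to $L$ lies in $d^{-1}\cO$. In case (Q) we take an integer that works for $\cO_B$, so that $d$ does not depend on $L$. Every order containing $\cO$ lies in $d^{-1}\cO$, and the same holds after completion. We put
\[
N_L=8\,m(m-1)\,d\,d_L\,N_0.
\]

A \emph{form} is a non-degenerate skew-Hermitian form $s$ on $W$, linear in the first variable, whose adjoint involution is $\ast$. Forms exist and are unique up to $F^\times$. Each form makes $W$ a symplectic $\QQ$-space by $\langle\cdot,\cdot\rangle=\Tr_{L/\QQ}s$. The dimension $2g$ of this space does not depend on $L$.

\begin{definition}
Put $q=2$ in case \textup{(Q)} and $q=1$ in case \textup{(U)}. A \emph{datum} is a triple $(L,s,J)$, where $s$ is a form and $J\in L\otimes\RR$ satisfies $J^2=-1$ and $J^\tau=-J$, such that $H$ has index $q$. Its \emph{type} $\Phi$ is the set of embeddings $L\to\CC$ that send $J$ to $i$. The datum is \emph{algebraic} if $\Phi$ is lifted from a CM type of a CM subfield of $L$.
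\end{definition}

The condition on the index says that $H$ is positive at the infinite places $v\neq v_0$, and that its signature at $v_0$ is $(2,2)$ or $(n,1)$. For a given $s$ this determines $J$ at each real place and leaves two choices at the complex place. All data are algebraic in case (U).

Let $T$ be the norm one torus of $L/F$, and put $T_\infty=T(F\otimes\RR)$. In case (U) this group is compact and we put $u=1$. In case (Q) it is the product of a compact group and $\RR_{>0}$. We then fix a unit $u\in T(F)$ of infinite order with
\begin{equation}\label{unit}
\vol(T_\infty/u^\ZZ)\leq d_L^C.
\end{equation}
To find it, note that the regulator of $L$ is at most $d_L^C$, and that non-zero vectors in the logarithmic unit lattice have length at least $1/C$. This lattice therefore has a $\QQ$-basis of length at most $d_L^C$. Its rank exceeds that of $\cO_F^\times$ by one. We take $u=\varepsilon/\varepsilon^\tau$ for a basis element $\varepsilon$ outside the $\QQ$-span of $\cO_F^\times$.

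The group $\Delta(N)=\Gamma(N)\times u^\ZZ$ acts on $(A_\Lambda,\cL_\Lambda)$ for every even $\cO$-lattice $\Lambda\subset W$.

\begin{definition}
For a $\Delta(N)$-invariant class $\xi$, define a homomorphism $\theta(\xi)$ on $\Gamma(N)$ as follows. In case \textup{(U)} put $\theta(\xi)=c(\xi)$. In case \textup{(Q)} let $\theta(\xi)(\gamma)$ be the value of $c(\xi)$ on $[\gamma]\times[u]\in H_2(\Delta(N),\ZZ)$.
\end{definition}

This definition applies to any model of $(A_\Lambda,\cL_\Lambda)$ and of the action over a ring $R$, and it then gives a homomorphism to $R$.

\begin{lemma}\label{algebraic}
A datum with $S^{\Delta(N)}\neq0$ is algebraic.
\end{lemma}

\begin{proof}
Only case (Q) needs a proof. Choose $\Lambda$ with $S_\Lambda^{\Delta(N)}\neq0$. By Lemma \ref{scalar} a power of $u$ acts on $S_\Lambda$ by a scalar, which must be $1$. So $\det(u)=\prod_{\iota\in\Phi}\iota(u)^2$ is a root of unity. For any unit $\varepsilon$ of $L$, a positive power of $\varepsilon/\varepsilon^\tau$ lies in $u^\ZZ$. Since $\Phi\tau=\ol{\Phi}$, the algebraic character $\Phi-\ol{\Phi}$ is trivial on a subgroup of finite index of $\cO_L^\times$. By the theorem of Artin and Weil \cite{We}, such a character is lifted from a totally real or CM subfield. It is non-zero and changes sign under complex conjugation, so the subfield is CM.
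\end{proof}

\subsection{The archimedean computation}

\begin{proposition}\label{phi_one}
For each datum there is an element $\varphi_1\in\Hom_{K_\infty}(\frp,\sS)$ such that, for every $\xi\in S^{\Delta(N)}$, the class $\theta(\xi)$ is represented by the closed form
\begin{equation}\label{theta_form}
Z\longmapsto\Bigl(h\mapsto\int_{T_\infty/u^\ZZ}\Theta\bigl(\omega(ht)\varphi_1(Z)\otimes\xi\bigr)\,dt\Bigr).
\end{equation}
It depends only on $(W_\RR,H)$ with its action of $G_\infty\times T_\infty$.
\end{proposition}

Up to isomorphism the group $G_\infty\times T_\infty$ does not depend on $L$, and its action on $(W_\RR,H)$ is determined by finitely many signs. So only finitely many elements $\varphi_1$ occur.

\begin{proof}
At each place $v\neq v_0$ we use the Gaussian, which is invariant and spans the local Koszul cohomology. It remains to construct the cocycle of Lemma \ref{forms} at $v_0$.

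In case (U) take $D=X$ and put $\varphi^{0,1}(hK_\infty)=h\varphi^0$. The group acts trivially on $H^1(\cK^\bullet)$, and $\dbar$ is injective on $\cK^0$. Hence there is a unique form $\varphi^{1,0}$ with $d\varphi^{0,1}+\dbar\varphi^{1,0}=0$. By uniqueness it is invariant under $G_\infty\times T_\infty$, and by injectivity it is closed. Let $\varphi_1$ be its value at the base point, and give $T_\infty$ volume one.

In case (Q) the place $v_0$ splits in $L$. So $W_{v_0}=Y\oplus Y'$ with $Y$ and $Y'$ isotropic and $J$-stable, and $G_\infty\times T_\infty$ acts through $\GL(Y)$. We identify $(Y,J)$ with $\CC^2$ and use the Schr\"odinger model $\sS(Y)$. The antiholomorphic vectors of $Y$ act by the derivatives $\partial/\partial\ol{y}_j$. Those of $Y'$ act by multiplication with linear forms in $y_1,y_2$. Thus $\cK^\bullet$ is the complex of Schwartz $(0,\ast)$-forms on $Y$ with values in the exterior algebra on a basis $\be_1,\be_2$ of $Y$, with differential $\dbar_y+\sum_jy_j\be_j$. The coefficient of $\be_1\wedge\be_2$ at $y=0$ vanishes on coboundaries.

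Let $D=X\times\RR_{>0}$ be the space of positive Hermitian matrices $\beta$, and put $b_j=\sum_i\ol{y}_i\beta_{ij}$. With $\delta=d+\dbar_y$, consider the form of Mathai--Quillen type
\[
\varphi=\exp\bigl(-y_1b_1-y_2b_2\bigr)\,(\be_1-\delta b_1)\wedge(\be_2-\delta b_2).
\]
Its total differential is $\sum_jy_j(\be_j-\delta b_j)\wedge\varphi=0$. Its coefficient of $\be_1\wedge\be_2$ at $y=0$ is $1$. That coefficient therefore detects $H^2(\cK^\bullet)$, and we obtain
\begin{equation}\label{omega_complex}
(\omega(h)f)(y)=\det(h)^{-1}f(h^{-1}y)\qquad\text{for }h\in\GL(Y).
\end{equation}
The $b_j$ transform like the $\be_j$, so $\varphi$ is invariant for this action. Lemma \ref{forms} applies to a non-zero multiple of $\varphi$.

Write $\beta=\varrho\beta_1$ with $\det\beta_1=1$. We have $\varphi^{2,0}=\exp(-y_1b_1-y_2b_2)\,db_1\wedge db_2$. Evaluation on $[\gamma]\times[u]$ integrates the coefficient of $d\varrho/\varrho$ over a fundamental interval for $u$ and along a path for $\gamma$. This gives (\ref{theta_form}). Identifying $\frp$ with the traceless Hermitian matrices, we find, up to a non-zero constant,
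\begin{equation}\label{phi_explicit}
\varphi_1(\mathrm{diag}(1,-1))=\ol{y}_1\ol{y}_2\exp(-|y|^2).\qedhere
\end{equation}
\end{proof}

The next result shows that $\varphi_1$ accounts for every harmonic form that a theta lift can produce.

\begin{proposition}\label{unique}
Let $s$ be a form, and let $\omega'$ be a unitary representation of $G_\infty\times T_\infty$ on $\sS$ that is compatible with the Heisenberg operators. Let $f\colon\sS\to C^\infty(G_\infty)$ be continuous, $G_\infty$-equivariant and $T_\infty$-invariant for $\omega'$. Let $\varphi\in\Hom_{K_\infty}(\frp,\sS)$ satisfy $f\circ\varphi\neq0$. Then $f\circ\varphi$ is an eigenvector of the Casimir operator. It is harmonic if and only if $\omega'=\omega_J$ for some datum $(L,s,J)$. In that case it is a multiple of $f\circ\varphi_1$.
\end{proposition}

\begin{proof}
For any datum, $\omega'$ and $\omega_J$ differ by a unitary character of $T_\infty$. At an infinite place $v\neq v_0$, the only $\SU(m)$-invariant line in the local oscillator representation is spanned by the Gaussian. Since $f\circ\varphi\neq0$, the torus $T(F_v)$ fixes it under $\omega'$. So $\omega'=\omega_J$ at $v$, and it remains to study $v_0$.

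In case (U) the finite vectors of the Fock model are polynomials in $z_1,\dots,z_n,w$. The element $\mathrm{diag}(t,\dots,t,t^{-n})$ acts on $z^\alpha w^j$ by $t^{|\alpha|+nj+n}$, and on $\frp\otimes\CC$ with the weights $t^{\pm(n+1)}$. As $n\geq2$, a match forces $|\alpha|=1$ and $j=0$. So $\Hom_{K_\infty}(\frp,\sS)$ has dimension at most one, and its elements have pure Hodge type.

If $\varphi_1$ were zero, then $\varphi^0\in\cK^1$ would be fixed by $\SU(n,1)$. This would embed the standard representation or its dual in the unitary representation $\sS$, which is impossible. Hence $\varphi$ is a multiple of $\varphi_1$. The values of $\varphi_1$ are fixed by $\omega_J(T_\infty)$, which forces $\omega'=\omega_J$. The form $f\circ\varphi_1$ is closed and of pure type, so it is harmonic.

In case (Q), the scalar $t\in\CC^\times$ acts on $\sS(Y)$ by $\phi(y)\mapsto\epsilon(t)|t|^{-2}\phi(y/t)$ for a unitary character $\epsilon$. The map
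\[
\phi\longmapsto\int_{\CC^\times}\phi(ty)\,\epsilon(t)^{-1}|t|^2\,d^\times t
\]
sends $\sS(Y)$ onto the space $I_\epsilon$ of smooth functions on $Y\smallsetminus\{0\}$ that are homogeneous for the character $\epsilon(t)|t|^{-2}$. Every invariant distribution factors through this map. Indeed, it does so on functions supported away from the origin, and no non-zero distribution supported at the origin is invariant because $\epsilon$ is unitary. So $f$ factors through $I_\epsilon$.

The space $I_\epsilon$ is a unitary principal series of $\SL_2(\CC)$. The Casimir operator acts on it by a scalar, and $\frp\otimes\CC$ occurs in it at most once. This type occurs and the scalar is zero exactly when $\epsilon(t)=(\ol{t}/t)^{\pm1}$. By (\ref{omega_complex}) these two characters give $\omega_J$ for the two choices of $J$. For $\epsilon(t)=\ol{t}/t$, the image of (\ref{phi_explicit}) in $I_\epsilon$ is
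\[
\ol{y}_1\ol{y}_2\int_{\CC^\times}|t|^4\exp(-|ty|^2)\,d^\times t\neq0.
\]
Thus the image of $\varphi_1$ spans $\Hom_{K_\infty}(\frp,I_\epsilon)$, which proves the last assertion.
\end{proof}

\section{Theta lifts and their level}\label{sec_lifts}
We first deduce from the theta correspondence that the classes $\theta(\xi)$ span $H^1_L(N)$. We then bound the lattices that are needed.

\subsection{Generation by theta classes}
For each form $s$, the action of $G(F)\times T(F)$ on $\sS\otimes S$ extends to the Weil representation $\Omega=\Omega_\infty\otimes\Omega_f$ of $G(\AA)\times T(\AA)$, see \cite{Kd}. In case (Q) we use the splitting of the quaternionic dual pair, for which $\epsilon=1$ at $v_0$. As $G_\infty$ has no non-trivial characters, $\Omega_f$ extends the action of $G(F)$ on $S$ defined in Section \ref{sec_heis}. For a character $\eta$ of $[T]=T(F)\backslash T(\AA)$, let $\Pi(s,\eta)$ be the span of the functions
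\begin{equation}\label{lift}
h\longmapsto\int_{[T]}\Theta\bigl(\Omega(h,t)(\varphi\otimes\xi)\bigr)\,\eta(t)^{-1}\,dt
\end{equation}
on $G(\AA)$. We use the following known results.

\begin{theorem}\label{automorphic}\leavevmode
\begin{enumerate}
\item In case \textup{(Q)}, the space $\Pi_L$ is the sum of the spaces $\Pi(s,\eta)$ over all forms $s$ and all $\eta\neq1$.
\item In case \textup{(U)}, the coefficients of every harmonic $1$-form on $\Gamma(N)\backslash X$ lie in the sum of the spaces $\Pi(s,\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorem 6.1]{Ch}, see also \cite{IP}, the similitude theta lift of a Hecke character $\chi$ of $L$ to $(B\otimes_F\AA)^\times$ is the Jacquet--Langlands transfer of its automorphic induction, and it is zero if there is no such transfer. The induction is cuspidal exactly when $\chi$ is non-trivial on $T(\AA)$. The restrictions of the forms in this lift to $G(\AA)$ are spanned by the lifts (\ref{lift}) and their conjugates under $B^\times$. Conjugation multiplies $s$ by a reduced norm. Moreover, every form $s$ arises from a choice of additive character. This gives (1).

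Assertion (2) is the degree one case of the theorem of \cite[\S7]{BMM} that the cohomology of small degree is generated by theta lifts. For $n=2$ see also \cite{GR}. In degree one the lifts come from unitary groups of skew-Hermitian lines, up to twists that are trivial on $G(\AA)$. The tensor product of $W$ with such a line is $W$ with a form $s$.
\end{proof}

\begin{proposition}\label{span}
The space $H^1_L(N)$ is the span of the classes $\theta(\xi)$, where $(L,s,J)$ runs through the data with field $L$ and $\xi$ runs through $S^{\Delta(N)}$.
\end{proposition}

\begin{proof}
By Theorem \ref{automorphic}, a harmonic form representing a class of $H^1_L(N)$ is a finite sum of forms $f\circ\varphi$, where $f$ is the map (\ref{lift}) for some $s$, $\eta$ and $\xi$. We average over $K_\infty$, over $U(N)$, and over the maximal compact subgroup $T_c$ of $T(\AA_f)$. So we may assume that $\varphi\in\Hom_{K_\infty}(\frp,\sS)$, that $\xi$ is fixed by $U(N)$, and that $T_c$ acts on $\xi$ through $\eta$.

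Apply Proposition \ref{unique} with $\omega'=\Omega_\infty\otimes\eta_\infty^{-1}$. The summands with non-zero Casimir eigenvalue add up to zero, and we discard them. For each remaining summand we have $\omega'=\omega_J$ for a datum, and we may take $\varphi=\varphi_1$. Since $\Omega(u)=\omega_J(u)\otimes\eta_\infty(u)\Omega_f(u)$, the unit $u$ acts on $\xi$ by $\eta(u)=1$. So $\xi$ lies in $S^{\Delta(N)}$, and so do its translates under $T(\AA_f)$. Splitting $[T]$ into its finitely many cosets modulo $T_\infty T_c$ writes $f\circ\varphi_1$ as a linear combination of forms (\ref{theta_form}).

The opposite inclusion needs a proof only in case (Q). Write $\Omega_\infty=\omega_J\otimes\nu$. The character $\nu$ of $T_\infty$ is non-trivial by (\ref{omega_complex}). Fourier expansion on $[T]$ writes (\ref{theta_form}) as a finite sum of lifts (\ref{lift}) with $\eta_\infty=\nu$. Its coefficients thus lie in $\Pi_L$, and it is harmonic by Proposition \ref{unique}.
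\end{proof}

\subsection{A bound for the lattices}
The argument at the non-split places below is a quantitative version of the lattice model technique of Howe, cf.\ \cite[Chapitre 5]{MVW}. We need it in every residue characteristic and uniformly in $L$.

\begin{proposition}\label{level}
Let $(L,s,J)$ be a datum and let $N$ be a multiple of $N_L$. Then $S^{\Delta(N)}$ is the sum of the spaces $S_\Lambda^{\Delta(N)}$, where $\Lambda$ runs through the even $\cO$-lattices with $N^{131}\Lambda^\sharp\subset\Lambda$.
\end{proposition}

\begin{proof}
We may assume that $S^{U(N)}\neq0$. Write $S=\bigotimes'_vS_v$ over the finite places of $F$, and choose a maximal even $\cO$-lattice $\Lambda_0$. In the first three steps we complete everything at a place $v$ above a prime $p$.

\emph{Step 1: we have $N^3\Lambda_0^\sharp\subset\Lambda_0$.} Let $\frs$ be the $\tau$-stable fractional ideal generated by $s(\Lambda_0,\Lambda_0)$, and let $\frd$ be the different of $L/\QQ$. Evenness means that $\frs\subset2\frd^{-1}$. Let $\varpi$ generate a prime of $L$ above $v$. The lattice $\varpi^{-1}\Lambda_0$ is not even, so
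\begin{equation}\label{scale}
2\varpi\varpi^\tau\frd^{-1}\subsetneq\frs\subset2\frd^{-1}.
\end{equation}
The order $\cM=\End_{\cO_L}(\Lambda_0)$ lies in $d^{-1}\cO$, and $\cM\Lambda_0^\sharp=\lambda\Lambda_0$ for some $\lambda\in L_v^\times$. As $\Lambda_0^\sharp$ is stable under $\cO$, we get
\[
d\lambda\Lambda_0\subset\Lambda_0^\sharp\subset\lambda\Lambda_0.
\]
The first inclusion gives $d\lambda\frs\subset\frd^{-1}$. By (\ref{scale}) the element $2p^2d\,d_L\lambda$ is integral. This proves the claim if $p\mid N$.

Suppose that $p\nmid N$. Then $\Lambda_0^\sharp=\frs^{-1}\Lambda_0$, and $U_v(N)$ is the stabilizer of $\Lambda_0$. By (\ref{scale}) the lattice is self-dual unless $v$ is inert and $\frs=(p)$. In the latter case $s/p$ is unimodular, so $\Lambda_0$ has a hyperbolic plane as an orthogonal summand. The group $\SL_2(\cO_{F_v})$ of this plane lies in $U_v(N)$. Consider an invariant vector in the Schr\"odinger model $C_c^\infty(L_v)$ of the plane. Invariance under the upper unipotent subgroup forces its support into $\cO_{L_v}$. By Fourier transform, invariance under the lower one makes it periodic under $p^{-1}\cO_{L_v}$. So the vector is zero. This contradicts $S^{U(N)}\neq0$ and proves the claim.

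Now normalize $\val(p)=1$ and put $a=4\val(N)$. Let $U'\subset G(F_v)$ be the group of elements that preserve $\Lambda_0$ and are congruent to $1$ modulo $p^a\cM$. It is contained in $U_v(N)$. We show that
\begin{equation}\label{local_claim}
S_v^{U'}\subset\sum_{t\in T(F_v)}S_{v,\,tp^{16a}\Lambda_0}.
\end{equation}

\emph{Step 2: split places.} Here $W_v=Y\oplus Y'$ and $\Lambda_0=\Lambda_Y\oplus\Lambda_{Y'}$. The group $G(F_v)=\SL(Y)$ acts linearly on $S_v=C_c^\infty(Y)$, and $T(F_v)$ acts by dilations, up to scalars. If $a=0$, an invariant function is a linear combination of dilates of the characteristic function of $\Lambda_Y$. If $a>0$, the $U'$-orbit of a primitive vector $y\in\Lambda_Y$ is $y+p^a\Lambda_Y$. In both cases $S_v^{U'}$ lies in the span of the dilates of functions on $\Lambda_Y/p^a\Lambda_Y$. These functions are fixed by $\sigma(p^a\Lambda_0)$, which proves (\ref{local_claim}).

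\emph{Step 3: non-split places.} By Lemma \ref{scalar} and strong approximation, $U'$ acts on $S_{v,\Lambda_0}$ by a character $\kappa$ with $\kappa^8=1$. It permutes the summands of the eigenspace decomposition
\[
S_v=\bigoplus_{x\in W_v/\Lambda_0^\sharp}\sigma(x)S_{v,\Lambda_0}.
\]
Suppose that an invariant vector has a non-zero component at $x$, and let $l\geq0$ be minimal with $y=p^lx\in\Lambda_0$. That component is fixed by $\sigma(p^l\Lambda_0)$, so it suffices to prove $l\leq16a$. We may assume that $l\geq1$, so that $y\notin p\Lambda_0$.

Let $Z\in\cM\cap\Lie G(F_v)$. Put $j=l+a$ and $h=\exp(p^jZ)\in U'$. The series converges because $j\geq1$, and $j\geq2$ if $p=2$. Its terms of degree at least three lie in $p^{2j}\cM$. We have $hx-x\in\Lambda_0$, so $h$ acts on the summand of $x$ by $\kappa(h)\psi(-\langle x,hx\rangle/2)$. This scalar equals $1$, whence $4\langle x,hx\rangle\in\ZZ_p$. Since $\langle x,x\rangle=\langle x,Z^2x\rangle=0$, we obtain $4\langle y,Zy\rangle\in p^{l-a}\ZZ_p$. The element $s(y,Zy)$ lies in $F_v$, and $Z$ may be multiplied by any element of $\cO_{F_v}$. Therefore
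\[
\val s(y,Zy)\geq l-2a.
\]

For $w\in\Lambda_0$, the endomorphism $Z(z)=p^a\bigl(m\,s(z,w)w-s(w,w)z\bigr)$ is skew-adjoint, has trace zero and lies in $\cM$. Hence
\[
\val\bigl(m\Nm_{L/F}s(y,w)+s(w,w)s(y,y)\bigr)\geq l-3a.
\]
For $w=y$ the expression equals $(m-1)\Nm_{L/F}s(y,y)$, so $\val s(y,y)\geq l/2-2a$. For general $w$ we have $\val s(w,w)\geq-a$, and we deduce $\val s(y,w)\geq l/4-2a$. Thus $y\in\lambda\Lambda_0^\sharp\subset\lambda p^{-a}\Lambda_0$ for some $\lambda\in L_v$ with $\val\lambda\geq l/4-2a$. As $y\notin p\Lambda_0$, we have $\val\lambda<a+1$.

If $a\geq1$, this gives $l<12a+4\leq16a$. If $a=0$, then $L_v/\QQ_p$ is unramified and $0<\val\lambda<1$ is impossible. This proves (\ref{local_claim}).

\emph{Step 4: conclusion.} By (\ref{local_claim}), the space $S^{U(N)}$ is contained in the sum of the spaces $S_\Lambda$ with $\Lambda=tN^{64}\Lambda_0$ and $t\in T(\AA_f)$. These are even $\cO$-lattices with $N^{131}\Lambda^\sharp\subset\Lambda$. Each $S_\Lambda$ is a finite-dimensional unitary representation of $\Delta(N)$. Projecting to the invariants finishes the proof.
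\end{proof}

\section{The complexity of cycles}\label{sec_main}
It remains to estimate the homomorphisms $\theta(\xi)$ and the Faltings height. The main theorems then follow by taking traces.

\subsection{The size of a theta class}

\begin{proposition}\label{size}
Let $(L,s,J)$ be a datum, let $\Lambda$ be an even $\cO$-lattice, and put $r=\dim S_\Lambda$. Then $\lVert\theta(\xi)\rVert\leq d_L^C\sqrt r\,\lVert\xi\rVert$ for all $\xi\in S_\Lambda^{\Delta(N)}$.
\end{proposition}

\begin{proof}
Let $|\cdot|_1$ be the majorant at the base point of $D$. For $h\in G_\infty\times T_\infty$ put $|x|_h=|h^{-1}x|_1$. Apply the Sobolev inequality to the section $\omega(h)\varphi\otimes\xi$ on the unit ball of $|\cdot|_h$. Its covariant derivatives along the $h$-translate of a fixed orthonormal basis are $\omega(h)\varphi'\otimes\xi$, where $\varphi'\in\sS$ does not depend on $h$. The torus has volume $r$, and (\ref{brezin}) is isometric. Counting how often the ball covers the torus, we get
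\begin{equation}\label{sobolev}
|\Theta(\omega(h)\varphi\otimes\xi)|^2\leq C(\varphi)\,r\,\lVert\xi\rVert^2\cdot\#\{\lambda\in\Lambda:|\lambda|_h\leq2\}.
\end{equation}

We bound the last factor for $h=\gamma h_0t$, where $\gamma\in\Gamma(N_0)$, $t\in T_\infty$, and $h_0$ lies in a fixed compact subset of $G_\infty$. Since $\gamma\Lambda=\Lambda$, we may take $\gamma=1$. By Minkowski's theorem $\cO_L$ contains a $\QQ$-basis of $L$ whose conjugates are at most $d_L^C$ in absolute value. As $t$ commutes with $\cO$, it follows that $\cO$ contains a $\QQ$-basis of $\End_L(W)$ whose operator norms for $|\cdot|_h$ are at most $d_L^C$.

Applying this basis to a non-zero $\lambda\in\Lambda$ gives vectors of $\Lambda$ that span $W$. The covolume of $\Lambda$ is $r\geq1$, so Hadamard's inequality yields $|\lambda|_h\geq d_L^{-C}$. By a packing argument the last factor of (\ref{sobolev}) is at most $d_L^C$.

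Finally, join the base point of $X$ to its translate by $\gamma\in\Gamma(N)$ with a chain of $|\gamma|$ paths, each a $\Gamma(N_0)$-translate of one of finitely many fixed paths. Integrating (\ref{theta_form}) along this chain and using (\ref{unit}) gives the claim.
\end{proof}

\subsection{Heights of CM abelian varieties}
The link between CM heights and real zeros of $L$-functions is well known, cf.\ Granville--Stark \cite{GrS} for elliptic curves. We include the deduction for completeness.

\begin{proposition}\label{height}
Let $K$ be a CM field of degree $2g$, and let $A_K$ be an abelian variety of dimension $g$ with complex multiplication by $\cO_K$. Then $\hgt(A_K)\leq C_g\log d_K$.
\end{proposition}

\begin{proof}
Let $\chi$ be the quadratic character of $K$ over its maximal real subfield. The height depends only on the CM type. By the averaged Colmez formula \cite{AGHM,YZ} and the functional equation, its mean over the $2^g$ types is $\frac12L'(1,\chi)/L(1,\chi)+O_g(\log d_K)$. Faltings heights in dimension $g$ are bounded below. So it suffices to bound the logarithmic derivative.

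By Stark \cite[Lemmas 3 and 8]{St}, there is a constant $c_g>0$ such that any zero of $\zeta_K$ within distance $c_g/\log d_K$ of $1$ is real and is a zero of the zeta function of a quadratic subfield. By \cite{OA}, see also \cite{Ba,Ke}, every real zero $\beta\in(0,1)$ of a primitive quadratic Dirichlet $L$-function of conductor $f$ satisfies $(1-\beta)\log f\geq c$, where $c>0$ is absolute. After decreasing $c_g$, the function $L(z,\chi)$ therefore has no zero in that disc.

For $1\leq z\leq2$, the Hadamard product gives
\[
\frac{L'(z,\chi)}{L(z,\chi)}=\sum_\varrho\mathrm{Re}\,\frac1{z-\varrho}+O_g(\log d_K),
\]
where $\varrho$ runs through the non-trivial zeros. All terms are positive. At $z_0=1+1/\log d_K$ the left side is $O_g(\log d_K)$ by the Euler product. The zero-free disc gives $|z_0-\varrho|\leq C_g|1-\varrho|$. So each term at $1$ is at most a constant times the term at $z_0$, and the bound follows.
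\end{proof}

\subsection{Proof of the main theorems}

\begin{theorem}\label{integral}
Let $L$ be as in Section \ref{sec_data_def} and let $N$ be a multiple of $N_L$. Then $H^1_L(N)$ is spanned by homomorphisms $c\colon\Gamma(N)\to\ZZ$ with $\lVert c\rVert\leq N^C$.
\end{theorem}

\begin{proof}
Let $(L,s,J)$ be a datum, and let $\Lambda$ be an even $\cO$-lattice with $N^{131}\Lambda^\sharp\subset\Lambda$ and $S_\Lambda^{\Delta(N)}\neq0$. In particular $r\leq N^C$. By Propositions \ref{span} and \ref{level}, it suffices to show that $\theta(S_\Lambda^{\Delta(N)})$ lies in the span of the homomorphisms in $H^1_L(N)$ that satisfy the stated conditions.

\emph{An integral model.} By Lemma \ref{algebraic}, the type of the datum is lifted from a CM type $\Phi_K$ of a subfield $K\subset L$. Hence $A=A_\Lambda$ is the abelian variety $A_K\otimes_{\cO_K}\Lambda$, where $A_K=\CC^{\Phi_K}/\cO_K$. Let $K^\ast$ be the reflex field, and let $k$ be its ray class field modulo $12$. The field $K^\ast$ has bounded degree and is unramified outside $d_L$. Its discriminant and class number are thus at most $d_L^C$, and
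\begin{equation}\label{field}
[k:\QQ]\leq N^C,\qquad\rd(k)\leq12\rd(K^\ast)\leq N^C.
\end{equation}

Equip $A_K$ with its $\cO_K$-action, a compatible polarization and a full level $12$ structure. By the main theorem of complex multiplication \cite{Sh98}, the field of moduli of this structure lies in $k$. The structure has no non-trivial automorphisms, so it descends to $k$. We obtain a model of $A$ over $k$ with rational $12$-torsion. The dual variety has the same property, because $k$ contains the twelfth roots of unity. By \cite[Theorem 2.4]{Si}, all homomorphisms from $A$ to $A$ or to $A^\vee$ are then defined over $k$.

The variety $A$ has potentially good reduction and rational $3$- and $4$-torsion, so it has good reduction everywhere. Hence $A$, its $\cO$-action and the isogeny $\mu$ extend over $\cO_k$. This gives a pair $(\cA,\cL)$ as in Section \ref{sec_def}, with an action of $\Delta(N)$.

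The lattice $\Lambda$ contains a free $\cO_K$-module of index at most $d_K^{1/2}$. So $A$ is isogenous to a power of $A_K$ by an isogeny of at most that degree, and Proposition \ref{height} gives
\begin{equation}\label{height_bound}
\hgt(A)\leq C\log N.
\end{equation}

\emph{The conjugates.} Let $\iota\colon k\to\CC$ be any embedding. The $\End_L(W)$-module $H_1(A^\iota,\QQ)$ has the same dimension as $W$, so we may identify it with $W$. The complex structure commutes with $\cO$ and is therefore given by an element $J^\iota\in L\otimes\RR$. The relation $x^\vee\mu=\mu x^\ast$ for $x\in\cO$ is preserved by $\iota$. So the alternating form of $\cL^\iota$ is $\Tr_{L/\QQ}s^\iota$ for a form $s^\iota$, and $(J^\iota)^\tau=-J^\iota$. The index $q$ and the rank $r$ are unchanged. Thus $(A^\iota,\cL^\iota)$ comes from a datum $(L,s^\iota,J^\iota)$ and an even $\cO$-lattice.

For $\xi\in P^{\Delta(N)}$, the homomorphism $\theta(\xi)$ takes values in $\cO_k$, and base change gives $\iota\circ\theta(\xi)=\theta(\xi^\iota)$. Propositions \ref{span} and \ref{size} now show that
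\begin{equation}\label{conjugates}
\iota\circ\theta(\xi)\in H^1_L(N),\qquad\lVert\iota\circ\theta(\xi)\rVert\leq N^C\lVert\xi\rVert_\iota.
\end{equation}

\emph{Traces.} By Proposition \ref{small}, together with (\ref{field}) and (\ref{height_bound}), the module $P$ contains a $\QQ$-basis whose norms are at most $N^C$ at every embedding. The kernel of the action of $\Delta(N)$ on $\Lambda/8N^{131}\Lambda$ has index at most $N^C$. By Lemma \ref{scalar} this kernel acts on $P$ by scalars. These scalars are trivial, since $P^{\Delta(N)}\neq0$. We sum the basis over the finite quotient group, which acts by isometries. This gives elements $\xi_j\in P^{\Delta(N)}$ that span $P^{\Delta(N)}\otimes\QQ$ over $\QQ$ and satisfy $\lVert\xi_j\rVert_\iota\leq N^C$.

By (\ref{conjugates}), the homomorphisms
\[
c_j=\Tr_{k/\QQ}\circ\,\theta(\xi_j)\colon\Gamma(N)\longrightarrow\ZZ
\]
lie in $H^1_L(N)$ and satisfy $\lVert c_j\rVert\leq N^C$. Their $\QQ$-span contains $\sum_\iota\iota(x)\cdot\iota\circ\theta(\xi)$ for all $x\in k$ and $\xi\in P^{\Delta(N)}$. The embeddings of $k$ are linearly independent, so their $\CC$-span contains every $\iota\circ\theta(\xi)$. In particular it contains $\theta(S_\Lambda^{\Delta(N)})$.
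\end{proof}

\begin{theorem}\label{main_Q}
In case \textup{(Q)}, let $M$ be a congruence manifold covering $M_0$. The CM part of $H_2(M,\CC)$ is spanned by classes of closed oriented embedded surfaces, not necessarily connected, of total genus at most $C\vol(M)^C$.
\end{theorem}

\begin{proof}
Choose $N$ as in (\ref{level_index}). After averaging over $U(N)$, we see that the pullback of a CM class of $M$ lies in $\sum_LH^1_L(N)$.

Suppose that $H^1_L(N)\neq0$. Then some representation $\pi$ induced from $L$ has a non-zero $\SL_2(\cO_{F_v})$-fixed vector at every finite place $v\nmid dN$. Such a $\pi_v$ is a twist of an unramified representation. It is also isomorphic to its twist by the quadratic character of $L_v/F_v$, so this character is unramified. Hence $L/F$ is unramified outside $dN$. Since the degree of $L$ is fixed, we get $d_L\leq N^C$. So $N'=NN_L$ is at most $N^C$.

By Theorem \ref{integral}, the pullback of $H^1_L(N)$ to $\Gamma(N')$ lies in the span of integral CM classes $c$ with $\lVert c\rVert\leq N^C$. Transfer after pullback is multiplication by the degree. The transfers of these classes to $M$, taken over all $L$, therefore span the space of CM classes of $M$. Lemma \ref{cycles} provides dual surfaces of total genus at most $N^C$. If $M$ has cusps, we add the cusp tori, which span the kernel of $H_2(M,\CC)\to H^1(M,\CC)$.
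\end{proof}

\begin{theorem}\label{main_U}
In case \textup{(U)}, let $M$ be a congruence manifold covering $M_0$. Then $H_{2n-1}(M,\QQ)$ is spanned by closed oriented embedded hypersurfaces of volume at most $C\vol(M)^C$. Their dual classes in $H^1(M,\ZZ)$ have harmonic norm at most $C\vol(M)^C$.
\end{theorem}

\begin{proof}
The field $L$ is fixed, so we may take $N$ in (\ref{level_index}) to be a multiple of $N_L$. By Theorem \ref{integral}, all of $H^1(\Gamma(N),\CC)$ is spanned by integral classes $c$ with $\lVert c\rVert\leq N^C$. The transfer to $M$ is surjective on rational cohomology, and Lemma \ref{cycles} applies.
\end{proof}

\begin{remark}
If only finitely many fields $L$ occur, then (\ref{height_bound}) holds without Proposition \ref{height}. This is the situation in Theorem \ref{main_U}, and in Theorem \ref{main_Q} for covers whose levels are supported on a fixed finite set of primes. These cases therefore do not depend on the averaged Colmez formula or on \cite{OA}.
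\end{remark}

\begin{thebibliography}{AGHM}

\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard and K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).

\bibitem[Ba]{Ba} W. Banks, \emph{On the OpenAI proof that Landau--Siegel zeros do not exist}, arXiv:2610.15483.

\bibitem[BD]{BD} J. Brock and N. Dunfield, \emph{Norms on the cohomology of hyperbolic $3$-manifolds}, Invent. Math. 210 (2017).

\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. M{\oe}glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem[Bo]{Bo} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, Exp. 795, Ast\'erisque 237 (1996).

\bibitem[BSV]{BSV} N. Bergeron, M. H. \c{S}eng\"un and A. Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. 165 (2016).

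\bibitem[Bz]{Bz} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993).

\bibitem[Ch]{Ch} C. Chan, \emph{Period identities of CM forms on quaternion algebras}, arXiv:1807.09435.

\bibitem[Cl]{Cl} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups of $\SL(2n)$ and the first Betti number of arithmetic $3$-manifolds}, Duke Math. J. 55 (1987).

\bibitem[GR]{GR} S. Gelbart and J. Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $\UU(3)$}, Invent. Math. 105 (1991).

\bibitem[GrS]{GrS} A. Granville and H. Stark, \emph{ABC implies no ``Siegel zeros'' for $L$-functions of characters with negative discriminant}, Invent. Math. 139 (2000).

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).

\bibitem[IP]{IP} A. Ichino and K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, arXiv:1806.10563.

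\bibitem[Ka]{Ka} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977).

\bibitem[Kd]{Kd} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[Ke]{Ke} B. Kerr, \emph{A simpler proof that there are no Landau--Siegel zeros}, arXiv:2610.21099.

\bibitem[KS]{KS} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. 202 (2025).

\bibitem[Ku]{Ku} H.-U. Kufner, \emph{Deligne's conjecture on the critical values of Hecke $L$-functions}, arXiv preprint, 2024.

\bibitem[LaS]{LaS} J.-P. Labesse and J. Schwermer, \emph{On liftings and cusp cohomology of arithmetic groups}, Invent. Math. 83 (1986).

\bibitem[LS]{LS} A. Lubotzky and D. Segal, \emph{Subgroup growth}, Progress in Mathematics 212, Birkh\"auser, 2003.

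\bibitem[MB]{MB} L. Moret-Bailly, \emph{Sur l'\'equation fonctionnelle de la fonction th\^eta de Riemann}, Compositio Math. 75 (1990).

\bibitem[MR]{MR} V. K. Murty and D. Ramakrishnan, \emph{The Albanese of unitary Shimura varieties}, in: The zeta functions of Picard modular surfaces, CRM, Montr\'eal, 1992.

\bibitem[Mu]{Mu} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[MVW]{MVW} C. M{\oe}glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Mathematics 1291, Springer, 1987.

\bibitem[OA]{OA} OpenAI, \emph{Uniform exclusion of Landau--Siegel zeros}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[Po]{Po} A. Polishchuk, \emph{Abelian varieties, theta functions and the Fourier transform}, Cambridge University Press, 2003.

\bibitem[Sh79]{Sh79} G. Shimura, \emph{Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan 31 (1979).

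\bibitem[Sh98]{Sh98} G. Shimura, \emph{Abelian varieties with complex multiplication and modular functions}, Princeton University Press, 1998.

\bibitem[Si]{Si} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem[St]{St} H. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).

\bibitem[We]{We} A. Weil, \emph{On a certain type of characters of the id\`ele-class group of an algebraic number-field}, Proc. Int. Symp. on Algebraic Number Theory, Tokyo--Nikko, 1955.

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

\end{thebibliography}

\end{document}
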